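# Universality of the minimum spanning tree: high-dimensional tori, the hypercube and dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random minimum spanning trees of high-dimensional tori, of the hypercube, and of all robustly connected dense graphs have the same Gromov–Hausdorff–Prokhorov scaling limit as that of the complete graph. All three results follow from one theorem, whose percolation hypotheses are up-to-constants estimates in the subcritical phase.

## 1. Introduction

For a finite tree $T$, let $T/L$ be its vertex set with the metric $d_T/L$ and the uniform probability measure. Convergence of such spaces means convergence in distribution for the Gromov–Hausdorff–Prokhorov (GHP) topology.

Give the edges of $K_n$ i.i.d. continuous weights. The minimum spanning tree (MST) $T_n$ has diameter of order $n^{1/3}$ [2]. Addario-Berry, Broutin, Goldschmidt and Miermont [1] proved that
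$$T_n/n^{1/3}\longrightarrow\mathcal M,\tag{1.1}$$
where $\mathcal M$ is a random compact real tree of Minkowski dimension 3. They conjectured that $\mathcal M$ is also the limit for a wide range of high-dimensional graphs.

Addario-Berry and Sen [3] confirmed this for the random 3-regular graph, and noted that the torus and the hypercube would require new ideas. Safsafi [17] found the order of the diameter for rank-one inhomogeneous weights, and Bhamidi and Sen [7] found different limits in the heavy-tailed case. Hladký and Viswanathan [12] determined the total weight of the MST along dense graph sequences, and asked for the extension of (1.1) to that setting.

More is known about critical percolation. The Erdős–Rényi scaling limit holds for certain graphon models [6], for the hypercube [8], and, for cluster sizes, on high-dimensional tori [9]. These results do not determine the MST, because almost all its vertices join the large critical clusters only after the critical window. To my knowledge, even the order of the diameter of the MST was unknown in each of the following three settings.

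**Theorem 1.** Let $T_n$ be the MST of one of the following graphs on $n\to\infty$ vertices.

**(a)** The torus $(\mathbb Z/r\mathbb Z)^d$ with i.i.d. continuous weights, with nearest-neighbour edges and fixed $d\ge11$, or with sufficiently spread-out edges and fixed $d>6$. Then $T_n/L_n\to\mathcal M$ for a deterministic sequence $L_n\asymp n^{1/3}$.

**(b)** The hypercube $\{0,1\}^k$ with i.i.d. continuous weights. Then $T_n/n^{1/3}\to\mathcal M$.

**(c)** A graph whose edges have independent exponential weights with uniformly bounded rates $J_{xy}$, where $\sum_{x\in S,y\notin S}J_{xy}\ge c|S|(n-|S|)$ for all $S$ and a fixed $c>0$. Let $\psi$ be the Perron eigenvector of $J$. Then
$$T_n/L_n\to\mathcal M,\qquad L_n=(\|\psi\|_2/\|\psi\|_3)^2 .$$
If $J$ converges in cut distance to a kernel whose $L^2$-normalised Perron eigenfunction is $\Psi$, then $L_n\sim n^{1/3}(\int\Psi^3)^{-2/3}$.

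The cut condition in (c) is the robustness condition of [12]. Taking $J$ to be an adjacency matrix covers arbitrary i.i.d. continuous weights. In (a), I do not prove that $L_n/n^{1/3}$ converges.

### The general theorem

Let $a=(a_{xy})$ be a symmetric, nonnegative, irreducible matrix with zero diagonal on a set $V$ of size $n$. Each edge $xy$ gets an independent exponential weight of rate $a_{xy}$, and $T=T_n$ is the MST. A *$t$-cluster* is a component of the graph of edges of weight at most $t$. Write $\mathcal C_t(x)$ for the $t$-cluster of $x$, and put
$$\tau_t(x,y)=\mathbb P(y\in\mathcal C_t(x)),\qquad\chi_t(x)=\mathbb E|\mathcal C_t(x)|.$$

Assume there are constants $C_0$ and $p\in(1,3/2)$, and numbers $t_c=t_c(n)\in[C_0^{-1},C_0]$, such that the following hold for $t=t_c-\epsilon$ whenever $n^{-1/3}\le\epsilon\le1/\log n$.

- **(H0)** $\sum_ya_{xy}\le C_0$. Moreover, either $a$ is invariant under a transitive group (the *transitive case*), or $a_{xy}\le C_0/n$ for all $x,y$ (the *dense case*).
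- **(H1)** $(C_0\epsilon)^{-1}\le\chi_t(x)\le C_0/\epsilon$, and $\mathbb P(|\mathcal C_t(x)|\ge s)\le C_0s^{-1/2}$ for all $s$.
- **(H2)** $\tau_t(x,y)\le g(x,y)+C_0/(\epsilon n)$, where $g\ge0$ is symmetric, independent of $\epsilon$, and satisfies $\sum_yg(x,y)^p\le C_0$.
- **(H3)** If $\epsilon=\Lambda n^{-1/3}$ with $\Lambda\ge1$ fixed, then $\tau_t(x,y)\ge(C_0\epsilon n)^{-1}$ for all but $o(n)$ vertices $y$, uniformly in $x$.

**Theorem 2.** Under (H0)–(H3) there is a deterministic sequence $L_n\asymp n^{1/3}$ such that $T_n/L_n\to\mathcal M$.

The proof has four parts.

1. A capacity estimate for invasion percolation shows that every vertex is close in $T$ to a large, barely subcritical cluster (Section 3).
2. A Doeblin argument across scales shows that large clusters merge at asymptotically multiplicative rates (Sections 4 and 5).
3. The mass of $T$ equidistributes over the emerging giant cluster (Section 6).
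4. A law of large numbers expresses distances through the number of clusters crossed, which allows a comparison with (1.1) (Section 7).

Treating subcritical clusters as particles of a multiplicative coalescent follows [5, 6, 8, 9]. In particular, [9] proves approximate multiplicativity on tori by a spectral contraction. The multiscale view of the diameter comes from [2], and the reduction to the emerging giant comes from [1].

## 2. Subcritical estimates

Constants $c,C$ depend only on $C_0$ and $p$. For random quantities, $o(\cdot)$ and $O_{\mathbb P}(\cdot)$ are meant in probability, and "whp" means with probability tending to one. **The limit $n\to\infty$ is always taken first**, followed by any other limits in the order listed.

We write $f(A)=\sum_{x\in A}f(x)$, and likewise $k(x,A)$ and $k(A,B)$ for a kernel $k$. A superscript $W$ refers to the graph with the vertex set $W$ deleted. Each $t$-cluster spans a subtree of $T$, determined by the weights inside it.

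We use the BK inequality and the tree-graph inequalities [4] freely. We also use *exposure*: given that $A$ is a $t$-cluster, the weights off $A$ keep their original law, so the remaining clusters are stochastically smaller than unconditioned ones.

Fix $t=t_c-\epsilon$, drop the subscript $t$, and call $t$-clusters *blocks*. Put $\bar\chi=\max_x\chi(x)$ and $\theta=1-1/p<1/3$. The hypotheses give
$$\mathbb E\min(|\mathcal C(x)|,s)\le C\sqrt s,\qquad\mathbb E|\mathcal C(x)|^k\le C_k\epsilon^{1-2k},\tag{2.1}$$
$$g(x,S)\le C|S|^\theta,\qquad\|\tau(x,\cdot)\|_{3/2}\le C.\tag{2.2}$$
BK and Cauchy–Schwarz, respectively, give the two bounds
$$\chi(y)-\bar\chi\,\tau(y,W)\le\chi^W(y)\le C\sqrt s+C\big(\epsilon^{-3}\mathbb P(|\mathcal C^W(y)|\ge s)\big)^{1/2}.\tag{2.3}$$

Given $\sigma>0$, a *chain* is a sequence of distinct blocks in which consecutive blocks are joined by an edge of weight at most $t+\sigma$.

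**Lemma 3.** Let $1\le s'\le s$ and $\sigma\sqrt s\le c_0$, a small constant. Call a block *big* if its size is at least $s$, and *small* otherwise. The following bounds hold in expectation.

1. There are at most $Cn\sigma s^{-1}2^{-k}$ chains with big ends and at least $k$ inner blocks, all small.
2. There are at most $Cn\sigma^2s^{-1}\sqrt{s'}$ chains with big ends and small inner blocks, one of which has size below $s'$.
3. The blocks of size below $s'$ whose $(t+\sigma)$-cluster contains a big block have total size at most $Cn\sigma\sqrt{s'/s}$.
4. The squared sizes of the $(t+\sigma)$-clusters containing no big block sum to at most $Cn\sqrt s$.

*Proof.* Given the blocks, a chain $(b_i)$ is present with probability at most $\prod\sigma a(b_i,b_{i+1})$. Expand over the endpoints of the joining edges and expose the blocks in turn.

The first edge contributes $Cn\sigma$. By (2.1), a small inner block together with the next edge contributes at most $C\sigma\sqrt s\le1/2$, or $C\sigma\sqrt{s'}$ if its size is below $s'$. An end block contributes $Cs^{-1/2}$ if it is big. It contributes $C\sqrt{s'}$ if it has size below $s'$ and is counted with its size.

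Now sum over the length of the chain. For (3), stop the chain at the first big block. For (4), take $s'=s$ and add the pairs of vertices lying in a single small block. ∎

**Lemma 4.** Let $\sigma\ge\epsilon$. Consider self-avoiding paths of length at least $L$ with all weights at most $t+\sigma$ and at most $k$ weights above $t$. The expected number of pairs of vertices joined by such a path is at most
$$Cn\epsilon^{-1}(C\sigma/\epsilon)^ke^{-c\epsilon L}.$$

*Proof.* Take such a path with exactly $j$ edges above $t$. Mark $i$ of its vertices, which can be done in at least $\binom Li$ ways. Record the endpoints, the marks and the $j$ edges in order. By BK, the expected number of records is at most $n\binom{i+j}j\bar\chi^{\,i+j+1}(C\sigma)^j$.

Multiply by $(2\bar\chi)^{-i}$ and sum over $i$. The expected number of pairs, multiplied by $(1+1/(2\bar\chi))^L$, is then at most $n\bar\chi\,2^{j+1}(C\sigma\bar\chi)^j$. Sum over $j\le k$. ∎

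**Lemma 5.** Let $f\ge0$ satisfy $\|f\|_p\le C$, and let $U$ be the union of the blocks of size at least $s$. For all sufficiently large integers $q$,
$$\mathbb Ef(U)^q\le C_q\big(s^{-1/2}+(\|f\|_1s^{-1/2})^q\big).\tag{2.4}$$
Moreover, for every $z$,
$$\mathbb E\big[|\mathcal C(z)|\,g(z,\mathcal C(z))^2\big]\le C/\epsilon.\tag{2.5}$$

*Proof.* Put $\mu_j=\mathbb E\sum_{|b|\ge s}f(b)^j$. By exposure, $\mathbb Ef(U)^q$ is at most a sum, over partitions of $q$ indices, of products $\prod\mu_{j_i}$. Hölder's inequality gives $\mu_j\le\max(\mu_1^q,\mu_q)^{j/q}$. Since $\mu_1\le C\|f\|_1s^{-1/2}$, it suffices to show that $\mu_q\le C_qs^{-1/2}$.

Associate a function to each rooted binary tree as follows. A leaf gets $\tau f$. A tree whose two subtrees have functions $F,F'$ gets $\tau(FF')$.

Mark vertices independently with probability $1/s$. A block of size at least $s$ contains a mark with probability at least $1/2$, while a given vertex is connected to a mark with probability at most $Cs^{-1/2}$. The tree-graph inequality therefore gives
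$$\mu_q\le Cs^{-1/2}\sum\|FF'\|_1,$$
where the sum is over the boundedly many pairs of trees with $q$ leaves in total.

By (2.2) and Young's inequality for kernels, $\tau$ maps $\ell^{1/\alpha}$ boundedly to $\ell^{1/(\alpha-1/3)}$ for $1/3\le\alpha\le1$. Put $\eta=1/3-\theta>0$. By induction and Hölder, the function of a tree with $j$ leaves is bounded in $\ell^{1/\alpha}$ for
$$\alpha=\tfrac13+\min(j\eta,\tfrac13).$$
Thus $\|FF'\|_1\le C_q$ once $q\eta\ge1/3$.

For (2.5), use the three leaf functions $\tau1_{\{z\}},\tau f,\tau f$ with $f=g(z,\cdot)$. The subtree containing the first has $\alpha=2/3$, and the other has $\alpha\ge1/3$, so their product is bounded in $\ell^1$. The remaining leg contributes $\bar\chi$. ∎

## 3. Every vertex is close to a large subcritical cluster

### 3.1 Invasion

Prim's algorithm from $x$ repeatedly accepts the lightest edge leaving the invaded set. It grows a subtree of $T$, and exhausts each $u$-cluster upon entering it. Let $\rho_u(x,y)$ be the number of vertices it invades before entering $\mathcal C_u(y)$. This is nonincreasing in $u$, and
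$$\rho_u(v,z)\le\rho_u(v,y)+\rho_u(y,z).\tag{3.1}$$

To see this, contract the $u$-clusters, and let $e$ be the heaviest edge on the $T$-path from a vertex $x$ to $z$. Prim's algorithm reaches $x$ before $z$ exactly when it starts on $x$'s side of $e$, and then it reaches $x$ before crossing $e$. Suppose that, from $v$, it reaches $x$ before $z$ but not before $y$. Then $y$ is on $x$'s side of $e$, so the algorithm from $y$ also reaches $x$ before $z$.

We run the algorithm on blocks in continuous time, and call this the *invasion*. Each vertex $z$ of the invaded set $Z$ has a height $h(z)$, equal to $t$ when $z$ is added. Initially $Z=\mathcal C(x)$. Raise the minimal heights at equal speed until some edge $zy$ with $y\notin Z$ has weight $h(z)$. Then add $\mathcal C(y)$ and continue.

Given the past, the edge $zy$ is found at rate $a_{zy}\,dh(z)$, and the new block has the law of $\mathcal C^Z(y)$. Put $Z(u)=\{z\in Z:h(z)>u\}$ and define the *area*
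$$\mathcal A=\sum_{z\in Z}(h(z)-t)=\int_t^\infty|Z(u)|\,du .$$
Each $Z(u)$ consists of the first few blocks invaded, and contains $\mathcal C_u(x)$ if it is nonempty. At the moment the block of $y$ is found,
$$|Z|=\rho_t(x,y),\qquad\mathcal A=\int_t^\infty\rho_u(x,y)\,du.\tag{3.2}$$

Fix $s$, and stop the invasion when it finds a block of size at least $s$, without adding that block. If the first block is that large, then $Z=\emptyset$. Define
$$\operatorname{cap}(Z)=\sum_{y\notin Z}a(Z,y)\,\mathbb P(|\mathcal C^Z(y)|\ge s).$$

**Lemma 6.** Let $1\le r\le s$ and $M\ge1$. Given $\mathcal C(x)$, with probability at least $1-3e^{-M}$, the following hold at all times up to the stop:
$$\int_t^\infty\operatorname{cap}(Z(u))\,du\le M,\tag{3.3}$$
$$\sum_{b\subseteq Z,\ |b|<r'}|b|\le C\sqrt{r'}\,\mathcal A+2Mr'\qquad\text{for }r'\in\{r,s\}.\tag{3.4}$$

*Proof.* The integrated rate of stopping is dominated by a standard exponential variable. For almost every $u$, when $h(z)$ passes through $u$, the set invaded at that moment is contained in the eventual $Z(u)$. Hence the integrated rate is at least the left side of (3.3).

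Let $Y$ be the sum in (3.4) without the first block. By (2.1) and the bound $e^y-1\le2y$ on $[0,1]$, the process $\exp(Y/r'-C\mathcal A/\sqrt{r'})$ is a supermartingale. The maximal inequality gives (3.4). ∎

**Lemma 7.** Suppose that $S\subseteq Z$, $|S|\ge|Z|/2$ and $\sum_{z\in Z}\tau(z,S)^2\le Q^2|Z|$. If $1\le s\le c(\epsilon Q)^{-2}$, then
$$\operatorname{cap}(Z)\ge c\epsilon|Z|/Q^2.$$

*Proof.* Put $e(z)=1+t\sum_{y\notin Z}a_{zy}\chi^Z(y)$. Splitting a path at its last visit to $Z$ gives $\chi(x)\le\sum_{z\in Z}\tau(x,z)e(z)$ for $x\in Z$. Sum over $x\in S$, and apply Cauchy–Schwarz and then (2.3):
$$\frac{c|Z|}{\epsilon^2Q^2}\le\sum_{z\in Z}e(z)^2\le Cs|Z|+C\epsilon^{-3}\operatorname{cap}(Z).$$
The assumption on $s$ lets us absorb the first term on the right. ∎

### 3.2 Nets

**Proposition 8.** Let $t=t_c-\Lambda n^{-1/3}$. Choose independently a uniform *net point* in each block of size at least $\Lambda^{-3}n^{2/3}$. Whp as $\Lambda\to\infty$, every $v\in V$ has a net point $x$ with
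$$d_T(v,x)\le\Lambda^{-1/2}n^{1/3},\qquad\int_t^\infty\rho_u(v,x)\,du\le\Lambda^{-1/2}n^{1/3},\qquad\rho_t(v,x)\le n^{2/3}.$$
Moreover, whp each net point is within distance $\Lambda^{-1/2}n^{1/3}$ of at least three quarters of its block.

*Proof.* The last assertion fails with probability at most $C\Lambda^6e^{-c\sqrt\Lambda}$, by Lemma 4. For the rest, we pass through blocks at a sequence of times. Put $\zeta=(1-3\theta)/16$.

*Getting started.* Take
$$R=n^{1/4},\quad Q=CR^\theta,\quad s=n^{2\zeta},\quad M=n^\zeta,\quad\epsilon=c/(Q\sqrt s).$$
By (H2) and (2.2), Lemma 7 applies with $S=Z$ to every set of size at most $R$. Whp the conclusions of Lemma 6 hold from every starting vertex.

Let $\mathcal A^*=C'MQ^2/\epsilon$ with $C'$ large. While $\mathcal A\le\mathcal A^*$, (3.4) gives $|Z|=O(MQ^3s)=O(Rn^{-\zeta})$. Hence (3.3) prevents the area from reaching $\mathcal A^*$. So the invasion from every $v$ reaches a vertex $x_{-1}$ with $|\mathcal C_{t_c}(x_{-1})|\ge n^{2\zeta}$, using volume and area at most $R$.

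*The scales.* Let $\epsilon_j=2^{-j}\epsilon_0$ for $0\le j\le j^*$, where $\epsilon_0\in[n^{-\zeta},2n^{-\zeta})$ and $\epsilon_{j^*}=\Lambda n^{-1/3}$. Fix $\gamma=\min(10^{-3},\zeta(3-2p)/20)$. At the scale $\epsilon=\epsilon_j$, with blocks taken at time $t=t_c-\epsilon$, put
$$N=\epsilon^3n,\quad M=N^\gamma,\quad s=\epsilon^{-2}M^{-3},\quad r=\epsilon^{-2}M^{-16},\quad\sigma=9M^7\epsilon .$$
Then $s_{j-1}\ge s_j/8$. Let $X_j$ contain one independent uniform vertex from each block of size at least $s$. We can take $X_{j^*}$ to be a subset of the net.

With probability at least $1-CN^{-1/2}$, the following five events hold.

- **(E1)** Every block has size at most $M\epsilon^{-2}$.
- **(E2)** Inequalities (3.3) and (3.4) hold from every block of size at least $s/8$, and from every block if $j=0$.
- **(E3)** Every chain with ends of size at least $r$ and inner blocks of size below $r$ has fewer than $M$ inner blocks.
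- **(E4)** Let $U$ be the union of the blocks of size at least $r$. Every set $Z$ with $s/8\le|Z|\le M^3\epsilon^{-2}$ satisfies $\sum_{z\in Z}\tau(z,Z\cap U)^2\le M^2|Z|$.
- **(E5)** If $j\ge1$, no path as in Lemma 4, with $k=M^{21}$ and $L=M^{22}/\epsilon$, joins $X_{j-1}$ to $X_j$.

Indeed, (E1) fails with probability at most $C_kNM^{-k}$ for every $k\geq 2$, by (2.1). For (E2), use Lemma 6 and the bound $CNM^5$ on the expected number of blocks of size at least $s/8$. When $j=0$, $M$ is a power of $n$, so a union bound over all vertices works. Event (E3) follows from Lemma 3(1), since $\sigma\sqrt r=9/M$. For (E5), Lemma 4 bounds the expected number of offending pairs by $n\epsilon^{-1}e^{-M}$, and each pair is selected with probability at most $8/s^2$.

For (E4), let $f_z$ be $g(z,\cdot)$ restricted to where it exceeds $\epsilon^2M^{-3}$. Then (H2) gives $\tau(z,Z\cap U)\le f_z(U)+C$. Also, by the choice of $\gamma$,
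$$\|f_z\|_1r^{-1/2}\le C\epsilon^{3-2p}M^{10}\le C\epsilon^{(3-2p)/2}.$$
For large fixed $q$, (2.4) therefore gives $\mathbb Ef_z(U)^q\le C_q\epsilon M^8$. Hence $\sum_zf_z(U)^q\le N^2s$ except with probability $C_qM^{11}/N$. On this event, the quadratic mean of $f_z(U)$ over any set of size at least $s/8$ is at most $(8N^2)^{1/q}\le M/2$. This proves (E4).

*One step.* Start the invasion from $x_{j-1}$, where $x_{j-1}\in X_{j-1}$ if $j\ge1$. Then (E2) applies, and $|\mathcal C_{t_c}(x_{j-1})|\ge s/8$.

While $\mathcal A\le M^4/\epsilon$, (3.4) gives $|Z|\le M^3\epsilon^{-2}$ and $|Z\setminus U|\le s/16$. By (E4), Lemma 7 then applies with $Q=M$ to each nonempty $Z(u)$ with $u>t_c$. The values $u\le t_c$ contribute at most $M^3/\epsilon$ to the area. So if the area reached $M^4/\epsilon$, the integral in (3.3) would be at least $cM^2>M$.

The invasion therefore stops with
$$\mathcal A\le M^4/\epsilon,\qquad|Z|\le M^3\epsilon^{-2}.\tag{3.5}$$
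Let $x_j\in X_j$ be the point in the final block. Every accepted weight is at most $t_c+8\mathcal A/s\le t+\sigma$.

For $j\ge1$, the $T$-path from $x_{j-1}$ to $x_j$ meets at most $M^{19}+1$ blocks of size at least $r$, including its first and last blocks. By (E3) it has at most $M^{21}$ edges above $t$. By (E5),
$$d_T(x_{j-1},x_j)\le M^{22}/\epsilon.\tag{3.6}$$
For $j=0$, (3.5) and (E1) give $d_T(x_{-1},x_0)\le R$.

*Summation.* The bounds (3.5) and (3.6), and the failure probabilities, form geometric series dominated by $j=j^*$, where $M=\Lambda^{3\gamma}$. Summing with (3.1) and (3.2) completes the proof. ∎

## 4. Large clusters merge multiplicatively

*Level $\lambda$* means time $t_c+\lambda n^{-1/3}$. For disjoint sets $A,B$ put
$$m_A=|A|n^{-2/3},\qquad r_{AB}=n^{-1/3}a(A,B),\qquad\kappa_{AB}=\frac{r_{AB}}{m_Am_B}.$$
We call $m_A$ the mass of $A$, and say that $A$ is *$\delta$-large* if $m_A\ge\delta$. Two clusters merge at rate $r_{AB}$ per unit level.

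Let $\Sigma_k=\sum_bm_b^k$, summed over the clusters at level $-\Lambda$. By (2.1), $\mathbb E\Sigma_k\le C_k\Lambda^{3-2k}$ for $k\ge2$. Matching lower bounds hold for $k=2,3$; for $k=3$, use $\chi(x)\le C\sqrt s+\mathbb E|\mathcal C(x)|^2/s$ with $s=c\epsilon^{-2}$. Exposure gives $\operatorname{Var}\Sigma_k\le\mathbb E\Sigma_{2k}$. Consequently, for $k=2,3$,
$$\frac{\Sigma_k}{\mathbb E\Sigma_k}=1+O_{\mathbb P}(\Lambda^{-3/2}),\qquad m_{\max}=O_{\mathbb P}(\Lambda^{-5/4}),\qquad\mathbb E\sum_{m_b<\delta}m_b^2\le C\sqrt\delta.\tag{4.1}$$
In particular, whp as $\Lambda\to\infty$, at least two clusters at level $-\Lambda$ are $\Lambda^{-3}$-large.

**Lemma 9.** Fix $\delta>0$ and levels $\lambda_0\le\min(\lambda,-1)$. Let blocks be the clusters at level $\lambda_0$. Let $A$ range over $\delta$-large clusters at level $\lambda$, and $B$ over $\delta$-large blocks disjoint from $A$.

1. The number of clusters $A$ has bounded expectation, and their masses are tight.
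2. As $\delta'\to0$, the blocks in the clusters $A$ that are not $\delta'$-large have total mass $o(1)$. Whp every chain at level $\lambda$ between two $\delta$-large blocks consists of $\delta'$-large blocks.
3. If $k\ge0$ is a deterministic kernel with row sums $o(n^{1/3})$, then $\max_{A,B}k(A,B)=o(n^{2/3})$.
4. If $\varphi_A:A\to[0,1]$ is determined by the weights inside $A$ and $\max_A\varphi_A(A)=o(n^{2/3})$, then $\max_{A,B}\sum_x\varphi_A(x)a(x,B)=o(n^{1/3})$.

*Proof.* For (1) and (2), apply Lemma 3 with $s=\delta_1n^{2/3}$ and $s'=\delta'n^{2/3}$. By its last part, every $A$ contains a big block whp as $\delta_1\to0$. Its other parts apply for each fixed small $\delta_1$.

Given $A$ and the weights inside it, a vertex outside $A$ lies in a $\delta$-large block with probability at most $C\delta^{-1/2}n^{-1/3}$. Together with (1) and Markov's inequality, this gives (3) and (4). ∎

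Now fix $\lambda\le-1$. Capital letters $A,B$ denote clusters at level $\lambda$. Blocks $b$, and the symbols $t,\tau,\mathcal C$, refer to level $-\Lambda$, where $\Lambda\ge2|\lambda|$. Put $\epsilon=\Lambda n^{-1/3}$, $q=\Lambda+\lambda$, and $\sigma=qn^{-1/3}\in[\epsilon/2,\epsilon]$.

**Lemma 10.** Let $F\ge0$ be an increasing function of vertex sets. Put $\Phi^W(y)=\mathbb EF(\mathcal C^W(y))$ for $y\notin W$, and $\Phi^W=0$ on $W$. The clusters $B$ of the graph with $W$ deleted satisfy
$$\sigma\sum_ya(B,y)\Phi^{W\cup B}(y)-e_B\le\sum_{b\subseteq B}F(b)\le\sigma\sum_ya(B,y)\Phi(y)+e_B,$$
where $\mathbb E\sum_B|B|e_B^2\le C\Lambda\sum_y\mathbb EF(\mathcal C(y))^2$.

*Proof.* Explore the cluster $B$ of a vertex $v$ by the invasion, stopping when all heights reach $t+\sigma$. The sum of $F$ over the added blocks has compensator $\int\sum_{z,y}a_{zy}\Phi^{W\cup Z}(y)\,dh(z)$, which lies between the two main terms. The associated martingale has second moment at most
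$$\sigma\sum_y\mathbb Ea(B,y)\,\mathbb EF(\mathcal C(y))^2.$$
Sum over $v$, using $\sum_v\mathbb Ea(B,y)\le Cn^{1/3}$. The initial blocks contribute at most $\sum_v\mathbb EF(\mathcal C(v))^2$. ∎

**Proposition 11.** There are constants $c_1,C_1>0$ such that, for all fixed $\lambda\le-1$ and $\delta>0$, whp
$$c_1\le\kappa_{AB}\le C_1$$
for all distinct $\delta$-large clusters $A,B$ at level $\lambda$.

*Proof.* The rows of $g$ and $ga$ are bounded in $\ell^p$ and have sums $O(n^\theta)$. By (2.4) and a union bound, whp all $\delta$-large $A$ satisfy
$$\|g1_A\|_\infty+\|ga1_A\|_\infty\le n^\zeta.\tag{4.2}$$
Note that $2\zeta+\theta<1/3$.

Expose such an $A$, and apply Lemma 10 with $W=A$ and $F(b)=a(A,b)$. Here $\Phi=\tau a1_A\le Cm_A/\Lambda+ga1_A$. The tree-graph inequality and (4.2) give
$$\Lambda\sum_y\mathbb EF(\mathcal C(y))^2\le Cn^{1/3}\|\Phi\|_2^2\le Cn^{4/3}\big(m_A^2\Lambda^{-2}+o(m_A)\big).$$
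Sum over $A$ and let $\Lambda\to\infty$. For all the pairs in question we obtain
$$\sigma(a\tau^{A\cup B}a)(A,B)-o(n^{1/3})\le a(A,B)\le\sigma(a\tau a)(A,B)+o(n^{1/3}).\tag{4.3}$$
The upper bound on $\kappa_{AB}$ follows from (H2) and Lemma 9(3), applied to $aga$.

*Lower bound for regular clusters.* Fix $Q_0\ge1$, and call $A$ *regular* if $\sum_{z\in A}g(z,A)^2\le Q_0|A|$. Suppose that $A$ and $B$ are regular. On $A$ define $\phi_A(z)=\tau(A,z)$, and define $\phi_B$ likewise on $B$. Whp $\phi_A\le g1_A+1$, so
$$\sum_A\phi_A\le2\sqrt{Q_0}\,|A|,\qquad\sum_A\phi_A1_{\{\phi_A>Q\}}\le4Q_0|A|/Q .$$

Split a path from $A$ to $B$ at its first visit to $B$ and its last earlier visit to $A$. By BK,
$$\tau(A,B)\le\sum_{z\in A,\,z'\in B}\phi_A(z)\Gamma(z,z')\phi_B(z'),\qquad\Gamma=ta+t^2a\tau^{A\cup B}a .$$
For terms in which one of the $\phi$ factors exceeds $Q$, use $\Gamma\le C/(\epsilon n)+C(a+aga)$. The second summand contributes $o(n^{2/3})$, by (4.2) and Lemma 9(3).

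Bound the left side below by (H3), applying Lemma 9(3) to the deficit $((C_0\epsilon n)^{-1}-\tau)_+$. For fixed $\Lambda$ this gives
$$\frac{c|A||B|}{\epsilon n}\le Q^2\,\Gamma(A,B)+\frac{CQ_0^{3/2}}Q\,\frac{|A||B|}{\epsilon n}+o(n^{2/3}).$$
Choose $Q$ large in terms of $Q_0$. The term $ta(A,B)=O(n^{1/3})$ in $\Gamma(A,B)$ is negligible. Hence (4.3) gives $\kappa_{AB}\ge c(Q_0)>0$ whp, at every fixed level $\lambda\le-1$.

*Removing regularity.* In the dense case $\tau(x,y)\le t(a\tau)(x,y)\le C/(\epsilon n)$ for $x\ne y$. We may therefore take $g=I$, and then every set is regular.

In the transitive case, average $g$ over the group to make it invariant. Apply Lemma 10 with $W=\emptyset$ and
$$F(b)=\min\Big(|b|,\ Q_0^{-1}\sum_{z\in b}g(z,b)^2\Big).$$
By transitivity and (2.5), $\Phi\le C/(Q_0\epsilon)$. By (2.1), $\mathbb E\sum_B|B|e_B^2\le Cn^2\Lambda^{-2}$. So for a large constant $Q_0$, whp as $\Lambda\to\infty$, irregular blocks carry at most a quarter of each $\delta$-large cluster.

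By Lemma 9(2), regular $\delta'$-large blocks carry at least half when $\delta'$ is small. Summing the regular case over pairs of such blocks gives $\kappa_{AB}\ge c(Q_0)/4$. ∎

**Proposition 12.** There are random variables $\kappa_n\in[c_1,C_1]$ such that, for all fixed $\lambda\le-1$ and $\delta>0$,
$$\max|\kappa_{AB}-\kappa_n|=o(1),$$
where the maximum is over distinct $\delta$-large clusters at level $\lambda$.

*Proof.* Let $\Omega$ be the infimum of the numbers $\omega\ge0$ such that, for every fixed $\lambda\le-1$ and $\delta>0$, whp these ratios lie in an interval of length $\omega$. Then $\Omega\le C_1$. We show that $\Omega\le(1-c)\Omega$.

Take limits $\delta'\to0$ and then $\Lambda\to\infty$. Condition on the configuration up to level $-\Lambda$. Let $\mathcal B$ be the set of $\delta'$-large blocks, and let $\kappa_-,\kappa_+$ be the extreme ratios among them. All sums over blocks below are restricted to $\mathcal B$, and $\tilde m_B=\sum_{b\subseteq B}m_b$.

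Let $0\le F(b)\le Km_b$, and put $\pi(F)=q\sum_bm_bF(b)$. Delete a union $W$ of blocks, and explore a cluster $B$. Count $F(b)$ whenever $b\in\mathcal B$ is found from another member of $\mathcal B$. Since $r_{bb'}\ge c_1m_bm_{b'}$, the compensator argument of Lemma 10 gives
$$\sum_{b\subseteq B}F(b)\ge c_1\tilde m_B\big[\pi(F)-Kq\,m_{\max}(m_W+m_B)\big]-e_B.\tag{4.4}$$
Since $r_{bb'}\le C_1m_bm_{b'}$, the errors satisfy, conditionally,
$$\mathbb E\sum_Bm_Be_B^2\le CK^2q\Sigma_3\,\mathbb E\sum_Bm_B^2.$$
The last expectation is $O_{\mathbb P}(1)$, while $q\Sigma_3$ and $qm_{\max}$ are $o(1)$ by (4.1).

Put $f(b,b')=r_{bb'}-\kappa_-m_bm_{b'}\ge0$ for $b\ne b'$, and $f(b,b)=0$. First expose $A$, and apply (4.4) with $W=A$ and $F(b)=\sum_{b'\subseteq A}f(b,b')$, for which $K=C_1m_A$. We have $\pi(F)=\sum_{b'\subseteq A}F'(b')$, where $F'(b')=q\sum_bm_bf(b,b')$. Next apply (4.4) to $F'$ with $W=\emptyset$. Using Lemma 9(2) and 9(4) to restore the omitted blocks, we obtain
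$$\kappa_{AB}\ge\kappa_-+c_1^2q^2\sum_{b\ne b'}m_b^2m_{b'}^2(\kappa_{bb'}-\kappa_-)-o(1).$$
The same argument applied to $\kappa_+m_bm_{b'}-r_{bb'}$ gives
$$\kappa_{AB}\le\kappa_+-c_1^2q^2\sum_{b\ne b'}m_b^2m_{b'}^2(\kappa_+-\kappa_{bb'})+o(1).$$
By (4.1), whp $q^2\sum_{b\ne b'}m_b^2m_{b'}^2\ge c$. So the ratios at level $\lambda$ lie in an interval of length $(1-c)(\kappa_+-\kappa_-)+o(1)$. Hence $\Omega=0$.

Finally, each $\kappa_{AB}$ is, up to $o(1)$, an average of ratios at any lower level. We may therefore take $\kappa_n$ to be the ratio of the two largest clusters at level $-\Lambda_n$, truncated to $[c_1,C_1]$, where $\Lambda_n\to\infty$ sufficiently slowly. ∎

**Corollary 13.** Let $A,B$ be distinct $\delta$-large clusters at a fixed level $\lambda\le-1$. The probability measure $a_{xy}/a(A,B)$ on $A\times B$ is within Prokhorov distance $o(1)$ of the uniform measure, for the metric $n^{-1/3}d_T$.

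*Proof.* By Proposition 12 and Lemma 9, the pair of level $-\Lambda$ blocks containing $(x,y)$ is, up to $o(1)$ in total variation, a pair of independent size-biased blocks of $A$ and $B$.

Replace $x$ by a uniform vertex of its block. Let $\varphi_A(x)$ be the probability that this moves it by more than $\Lambda^{-1/2}n^{1/3}$. By Lemma 4, the $\Lambda^{-5}$-large blocks contribute at most $C\Lambda^5e^{-c\sqrt\Lambda}n^{2/3}$ in expectation to $\sum_A\varphi_A(A)$. The other blocks of $A$ have mass $o(1)$ as $\Lambda\to\infty$, by Lemma 3(3) and 3(4) with $s=c\Lambda^{-2}n^{2/3}$.

Lemma 9(4) now shows that $x$ moves by $o(n^{1/3})$ whp. Treat $y$ in the same way. ∎

## 5. Comparison with the complete graph

Let $\xi(\lambda)=(\xi_1,\xi_2,\dots)$ be the limit of the ordered component masses of $G(n,(1+\lambda n^{-1/3})/n)$. We use the following facts from [5, 16]. Almost surely $\xi_1>\xi_2$. In probability, $\xi_1\to0$ as $\lambda\to-\infty$, while $\xi_1\to\infty$ and $\xi_2\to0$ as $\lambda\to\infty$.

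We also use Aldous's theorem [5, Proposition 4], in rescaled form. Join masses $m_i,m_j$ independently with probability $1-e^{-Qm_im_j}$, and suppose that
$$\Sigma_3/\Sigma_2^3\to\beta>0,\qquad Q-1/\Sigma_2\to y,\qquad m_{\max}/\Sigma_2\to0 .$$
Then the ordered component masses, multiplied by $\beta^{1/3}$, converge to $\xi(\beta^{-2/3}y)$. By truncation, this also holds for square-summable vectors of masses.

Let $U_\lambda$ be the largest cluster at level $\lambda$. Let $H_\Lambda(v,v')$ be the number of edges above level $-\Lambda$ on the $T$-path from $v$ to $v'$.

**Proposition 14.** Every sequence of $n$ has a subsequence, and an accompanying sequence $\Lambda\to\infty$, along which the following hold for some constants $\kappa,\beta>0$ and $y_0$.

1. In probability, $\kappa_n\to\kappa$, $\ \Sigma_3/\Sigma_2^3\to\beta$ and $\kappa\Lambda-1/\Sigma_2\to y_0$.
2. Put $\lambda^*=\beta^{-2/3}(\kappa\lambda+y_0)$. For every $\lambda$, the ordered masses at level $\lambda$, multiplied by $\beta^{1/3}$, converge in finite-dimensional distributions to $\xi(\lambda^*)$.
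3. Fix $\lambda>-\Lambda$, and let $v_1,\dots,v_k$ be independent and uniform in $U_\lambda$. The law of $(H_\Lambda(v_i,v_j))_{i,j}$ is within $o(1)$ in total variation of its counterpart for $K_n$, at the Erdős–Rényi parameters $\lambda^*$ and $(-\Lambda)^*$.

*Proof.* By (4.1) and a diagonal argument, we may assume that $\kappa_n$ and the mass vectors at the negative integer levels converge jointly in law, the latter in $\ell^2$. Call the limit of $\kappa_n$, which may at first be random, $\kappa$. We may also assume that $\mathbb E\Sigma_2$ and $\mathbb E\Sigma_3$ converge at each such level. Along a sequence of $\Lambda$, (4.1) then gives
$$\Sigma_3/\Sigma_2^3\to\beta,\qquad m_{\max}/\Sigma_2\to0,\qquad1/\Sigma_2-u_\Lambda\to0,$$
with $\beta$ and $u_\Lambda$ deterministic.

Fix $\Lambda$, and restrict to the $\delta$-large blocks at level $-\Lambda$. Their number is tight. By Proposition 12, the waiting times for their first connecting edges can be coupled, whp exactly, with independent exponentials of rates $\kappa_nm_bm_{b'}$.

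By Lemma 9(2), as $\delta\to0$ this restriction changes the largest masses at level $\lambda$ by $o(1)$. It also preserves, whp, the $T$-paths between uniform points of a large cluster. Hence the limiting masses at level $\lambda$ are those of Aldous's model with $Q=\kappa(\Lambda+\lambda)$.

The limiting largest mass at level $-1$ is almost surely positive and finite, by (4.1). Aldous's theorem and monotonicity in $Q$ therefore force $\kappa\Lambda-u_\Lambda$ to be tight. Thus $\kappa=\lim u_\Lambda/\Lambda$ is deterministic. Passing to a further sequence of $\Lambda$ gives (1), and Aldous's theorem gives (2).

After multiplying masses by $\beta^{1/3}$ and using $\lambda^*$ as time, the restricted model has the same limit as for $K_n$. Letting $\delta\to0$, and using $\xi_1>\xi_2$, gives (3). ∎

From now on we work along these sequences. Since $\xi_2\to0$, for fixed $\Lambda$ and $\delta$:
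$$\text{whp as }\lambda\to\infty,\text{ all }\delta\text{-large clusters at level }-\Lambda\text{ lie in }U_\lambda.\tag{5.1}$$

## 6. The mass measure

**Lemma 15.** Let blocks refer to $t=t_c-\epsilon$, where $\epsilon=\Lambda n^{-1/3}$, and put $s=\Lambda^{-3}n^{2/3}$. Fix $R$, and let $W$ be a deterministic set with $|W|\le Rn^{2/3}$. Modify the model by adding a deterministic number, at least $t$, to the weight of each edge between $W$ and $V\setminus W$.

Whp as $\Lambda\to\infty$, uniformly in these choices, Prim's algorithm from a uniform vertex $v$ enters a block of size at least $s/2$ before entering $W$.

*Proof. Dense case.* By (H1) and $\chi(z)\le1+t\,a(z,V)\bar\chi$, we have $a(z,V)\ge c$. While $|Z|\le n^{2/3}$, we have $\tau(y,Z\cup W)\le C(R+1)/\Lambda$ for $y\notin Z\cup W$. Hence (2.3) gives $\mathbb P(|\mathcal C^{Z\cup W}(y)|\ge s)\ge c\epsilon$.

Per unit area, the invasion therefore finds a block of size at least $s$ at rate at least $c\epsilon$. It enters $W$ at rate at most $CR\epsilon/\Lambda$. Up to area $\Lambda^{1/2}/\epsilon$, the smaller blocks have expected total size $O(\epsilon^{-2})=o(n^{2/3})$. The claim follows.

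*Transitive case.* Couple the original and modified weights so that they agree off $W$, with independent weights on the boundary of $W$.

In the original model, choose $x$ uniformly among the net points that Proposition 8 provides for $v$. Run the invasion from $v$ until it finds $b=\mathcal C(x)$, obtaining a set $Z$ and heights $h$. Let $Y$ be the set of vertices of $b$ within distance $2\Lambda^{-1/2}n^{1/3}$ of $v$. Then $|Y|\ge3|b|/4$.

Consider two random functions on $V$: the average over $y\in Y$ of the indicator of the $T$-path $[v,y]$, and the function $\sum_{z\in Z}(h(z)-t)a(z,\cdot)$. Set both to zero if the conclusion of Proposition 8 fails. Their laws are invariant under the group, and their $\ell^1$ norms are at most $C\Lambda^{-1/2}n^{1/3}$. Their sums over $W$ therefore have expectation at most $CR\Lambda^{-1/2}$. Consequently, whp:

- the path $[v,y]$ avoids $W$ for at least $|b|/2$ vertices $y\in b$;
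- every edge from a vertex $z\in Z\setminus W$ to $W$ has modified weight above $h(z)$.

Let $e_1,\dots,e_j$ be, in order, the accepted edges that are heavier than all later accepted edges. They lie on the path from $v$ to $b$, and $e_j$ enters $b$. Let $Z_i$ be the set invaded before $e_i$. All heights on $Z_i$ are at least the weight of $e_i$. So $e_i$ is the lightest edge leaving $Z_i\setminus W$ in the modified model.

The path to $e_i$ from $e_{i-1}$, or from $v$ when $i=1$, avoids $W$ and consists of lighter edges. By induction, the modified algorithm first leaves $Z_i\setminus W$ through $e_i$. It thus crosses $e_j$ before entering $W$, and arrives in a block of size at least $|b|/2$. ∎

**Proposition 16.** Let $\nu$ and $\mu_\lambda$ be uniform on $V$ and $U_\lambda$, respectively. As $\lambda\to\infty$, their Prokhorov distance for the metric $n^{-1/3}d_T$ is $o(1)$.

*Proof.* Call the components of $T-U_\lambda$ *branches*. Each is attached to $U_\lambda$ by one edge. By Proposition 8 and (5.1), as $\lambda\to\infty$ every vertex is within distance $o(n^{1/3})$ of $U_\lambda$. For the same reason, for each $\eta>0$, the set $U_\lambda$ has a partition into $O_{\mathbb P}(1)$ parts of diameter at most $\eta n^{1/3}$. Choose this partition using only the weights up to level $\lambda$.

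*Step 1: $\sum\nu(\text{branch})^2=o(1)$ as $\lambda\to\infty$.* Let $v,v'$ be independent uniform vertices. Run the invasion from $v$, with blocks at level $-\Lambda$, up to and including the first $\Lambda^{-3}$-large block. Call the resulting set $W$. By Proposition 8 and (4.1), whp $|W|\le2n^{2/3}$.

Given this exploration, Lemma 15 applies to $v'$. Hence, for large $\Lambda$, with probability close to one, $v$ and $v'$ reach $\Lambda^{-3}/2$-large blocks by disjoint $T$-paths. For large $\lambda$ both blocks lie in $U_\lambda$, so $v$ and $v'$ do not share a branch.

*Step 2: for fixed $\lambda$, as $\delta'\to0$, all but $o(1)$ of the mass of $\nu$ lies in branches whose attaching edge starts in a $\delta'$-large level $-1$ cluster.* Apply Lemma 15 after exposing a level $\lambda$ cluster $W$ with mass in $[1/R,R]$. Sum over $W$ using Lemma 9(1), and let $R\to\infty$. It follows that, whp as $\delta\to0$, the branch of $v$ contains a $\delta$-large level $-1$ cluster.

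Whp $U_\lambda$ also contains such a cluster. By (5.1), the two are joined at some level bounded in probability. Apply Lemma 9(2) to the $T$-path between them.

*Step 3: equidistribution.* Condition on the weights up to level $\lambda$ and on all weights off $U_\lambda$. For each level $-1$ cluster $B$ outside $U_\lambda$, condition also on the minimum weight between $B$ and $U_\lambda$. This determines the branches, and the cluster $B$ from which each one is attached.

The attachment points in $U_\lambda$ are then independent, with laws $a(B,\cdot)/a(B,U_\lambda)$. For $\delta'$-large $B$, this law is within Prokhorov distance $o(1)$ of $\mu_\lambda$, by Lemma 9, Proposition 12 and Corollary 13.

By Step 2, the conditional mean of the projection of $\nu$ onto $U_\lambda$ is therefore within $o(1)$ of $\mu_\lambda$. By Step 1, the projected mass of each part of the partition has conditional variance $o(1)$. Let $\eta\to0$. ∎

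## 7. Distances and the proof of Theorem 2

Blocks again refer to level $-\Lambda$, and $\epsilon=\Lambda n^{-1/3}$. Put
$$D_b=\sum_{x,y\in b}d_T(x,y),\qquad D=\sum_bD_b,\qquad S_k=\sum_b|b|^k,\qquad\bar D=\mathbb ED/\mathbb ES_2.$$
Lemma 4 gives the following bound, which also holds after deleting any vertex set:
$$\mathbb E\sum_b\sum_{x,y\in b}d_T(x,y)^k\le C_kn\epsilon^{-1-k}.\tag{7.1}$$

**Lemma 17.** $\mathbb ED\asymp n\epsilon^{-2}$ and $\operatorname{Var}D\le C\Lambda^{-3/2}(\mathbb ED)^2$.

*Proof.* Let $r=c/\epsilon$. A given open path of length at most $r$ remains open at time $t_c-1/r$ with probability bounded below. Hence the expected number of pairs joined by such a path is at most $Cnr$. For small $c$ this is at most $\mathbb ES_2/2$. Together with (7.1), this gives $\mathbb ED\asymp n\epsilon^{-2}$.

A $T$-path that avoids $W$ remains in the minimum spanning forest after $W$ is deleted. By BK, the expected number of pairs in a common block whose $T$-path meets $W$ is at most $|W|\bar\chi^2$. By Cauchy–Schwarz and (7.1),
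$$\mathbb ED^W\le\mathbb ED+C(|W|\,n\epsilon^{-5})^{1/2}.$$
Cauchy–Schwarz, (2.1) and (7.1) also give
$$\mathbb E\sum_bD_b^2\le Cn\epsilon^{-7},\qquad\mathbb E\sum_bD_b|b|^{1/2}\le Cn\epsilon^{-3}.$$
Exposing one block now yields $\operatorname{Var}D\le Cn\epsilon^{-7}+Cn^{3/2}\epsilon^{-11/2}$, as required. ∎

**Proposition 18.** Fix $\lambda>0$, and let $v,v'$ be independent and uniform in $U_\lambda$. As $\Lambda\to\infty$, the ratio $H_\Lambda(v,v')/\Lambda$ is tight and
$$d_T(v,v')=\bar D\,H_\Lambda(v,v')+o(n^{1/3}).$$

*Proof.* By Lemma 9, $H_1(v,v')$ is tight. The mass of $U_\lambda$ is bounded below in probability, so Lemma 4 shows that $n^{-1/3}d_T(v,v')$ is tight.

Fix $\Lambda$ and condition on the weights up to level $-\Lambda$. As $\delta\to0$, whp the path uses only $\delta$-large blocks. By Proposition 12 and Corollary 13, we may replace the connecting edges of these blocks by edges arriving at rates $\kappa m_bm_{b'}$, with independent uniform endpoints. Whp this changes the lengths of paths by $o(n^{1/3})$.

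In this model, count triples consisting of a starting vertex, an ending vertex and a chain of $j$ edges between their blocks, present at level $\lambda$. Require the $j+1$ distances travelled inside the blocks to lie in a given set $E$. The expected count, divided by $n^{4/3}$, is at most
$$\Sigma_2\big(\kappa(\Lambda+\lambda)\Sigma_2\big)^j\ \mathbb P\big((Y_0,\dots,Y_j)\in E\big).\tag{7.2}$$
Here the $Y_i$ are i.i.d. copies of the distance between a uniform pair of vertices lying in a common $\delta$-large block.

Let $\delta\to0$ and then $\Lambda\to\infty$. By (4.1), (7.1), Lemma 17 and Proposition 14(1), the conditional quantities satisfy
$$\mathbb EY_0=(1+o(1))\bar D\asymp\frac{n^{1/3}}\Lambda,\qquad\mathbb EY_0^2=O_{\mathbb P}(\bar D^2),\qquad\kappa(\Lambda+\lambda)\Sigma_2=1+O_{\mathbb P}(1/\Lambda).$$
Work on an event of probability close to one on which the implicit constants are bounded. Constants in the rest of this proof may depend on that event.

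For $j\le R\Lambda$, let $E$ be the event that $\sum Y_i$ deviates from its mean by more than $\eta n^{1/3}$. By Chebyshev's inequality, (7.2) sums over these $j$ to $O_{R,\eta}(1/\Lambda)$.

For $j>R\Lambda$, let $E=\{\sum Y_i\le j\bar D/2\}$. The lower-tail inequality for nonnegative variables with $\mathbb EY_0^2\le C\bar D^2$ gives $\mathbb P(E)\le e^{-cj}$. So (7.2) sums to $o(1)$ over these $j$ too.

Whp the sampled path is thus of neither exceptional kind. If $H_\Lambda>R\Lambda$, its length is then at least $cRn^{1/3}$, which is improbable for large $R$. Both assertions follow. ∎

**Lemma 19.** Suppose that $\max_z(a\tau^3)(z,z)=o(1)$ as $\Lambda\to\infty$, where $\tau^3$ is a matrix power. Then
$$\mathbb ED\sim\sum_z\chi(z)^2,\qquad\mathbb ES_3\sim\sum_z\chi(z)^3 .$$

*Proof.* The upper bounds follow from BK. Call the components of $\mathcal C(z)-z$ *arms*. Let $E_j(z)$ be the expected number of ordered $j$-tuples of vertices lying in distinct arms. Then $\mathbb ED\ge\sum_zE_2(z)$, $\ \mathbb ES_3\ge\sum_zE_3(z)$, and $E_1(z)=\chi(z)-1$.

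The tree-graph inequality gives
$$\Delta:=\mathbb E\sum_{\text{arms }A}|A|\,\tau(z,A)\le t\bar\chi\,(a\tau^3)(z,z)=o(\bar\chi).$$
Exposing one or two arms and using (2.3), we get $E_2\ge E_1^2-\bar\chi\Delta$ and $E_3\ge E_1E_2-2\bar\chi^2\Delta$. ∎

**Proof of Theorem 2.** Put $\Lambda'=-(-\Lambda)^*$. By Proposition 14(1) and (4.1), $\Lambda'\sim\mathbb ES_2/(\mathbb ES_3)^{2/3}$. After passing to further subsequences, the limit
$$\ell=\lim_\Lambda\lim_n\frac{\Lambda'\bar D}{n^{1/3}}=\lim_\Lambda\lim_n\frac{\mathbb ED}{n^{1/3}(\mathbb ES_3)^{2/3}}\tag{7.3}$$
exists and lies in $[c,C]$.

Let $\mathcal S_{\lambda,k}$ consist of $k$ independent uniform points of $U_\lambda$, with the metric $n^{-1/3}d_T$ and the empirical measure. As $k\to\infty$ and then $\lambda\to\infty$,
$$d_{\rm GHP}\big(T_n/n^{1/3},\mathcal S_{\lambda,k}\big)=o(1).\tag{7.4}$$
Indeed, by Proposition 8 and (5.1), the sample comes close to every net point, and hence to every vertex. Since the nets have tight cardinality, the empirical measure approximates $\mu_\lambda$. In turn, $\mu_\lambda$ approximates $\nu$ by Proposition 16.

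For fixed $\lambda$ and $k$, Proposition 18 shows that the distance matrix of the sample is $\ell H_\Lambda/\Lambda'+o(1)$.

All of this applies to $K_n$, by Section 8.3. There, (8.1) and Lemma 19 give $\bar D\sim n^{1/3}/\Lambda'$ at the Erdős–Rényi parameter $-\Lambda'$, so the corresponding constant is 1. By Proposition 14(3), the law of $\mathcal S_{\lambda,k}$ is therefore asymptotically that of the sample for $K_n$ with distances multiplied by $\ell$.

Combining (7.4) for both graphs with (1.1) gives $T_n/(\ell n^{1/3})\to\mathcal M$ along the subsequence.

Finally, define $L_n$ by
$$\mathbb E\exp(-\operatorname{diam}T_n/L_n)=\mathbb E\exp(-\operatorname{diam}\mathcal M).$$
Along every subsequence as above, $L_n/n^{1/3}\to\ell$. Every subsequence contains such a subsequence, so $L_n\asymp n^{1/3}$ and $T_n/L_n\to\mathcal M$. ∎

## 8. Proof of Theorem 1

For i.i.d. continuous weights the law of the MST does not depend on the weight distribution, so we may use exponential weights. We write $\mathsf p$ for the percolation probability.

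### 8.1 Tori

Put $a=1$ on edges, so that $\mathsf p=1-e^{-t}$. Let $\mathsf p_c$ be the critical probability of $\mathbb Z^d$. In the stated dimensions, percolation on $\mathbb Z^d$ has susceptibility of order $(\mathsf p_c-\mathsf p)^{-1}$ and critical cluster tail $O(s^{-1/2})$. Its cluster sizes stochastically dominate those of the torus. See [11] for these results and their original sources.

Hutchcroft, Michta and Slade [15, Theorem 1.3] prove that on the torus, for $\mathsf p<\mathsf p_c$,
$$\tau(x,y)\le C(1+|x-y|)^{2-d}+\frac C{(\mathsf p_c-\mathsf p)n}.$$
They also prove that $\tau(x,y)\ge c/((\mathsf p_c-\mathsf p)n)$ whenever $|x-y|\ge C$ and $A_2n^{-1/3}\le\mathsf p_c-\mathsf p\le A_1n^{-2/d}$, for suitable constants $A_1,A_2$.

Let $t_c$ correspond to $\mathsf p_c-A_2n^{-1/3}$. Since $d>6$, (H3) holds, and (H2) holds for any $p$ with $d/(d-2)<p<3/2$. Domination gives the upper bounds in (H1). The lower bound follows from (H3) at $\Lambda=1$ and the differential inequality $\partial_t\chi\le C\chi^2$ of [4]. Theorem 2 now gives (a).

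### 8.2 The hypercube

Put $a=1/k$ on edges. Let $t_c$ correspond to the value $\mathsf p_c$ at which $\chi$ equals a small fixed multiple of $n^{1/3}$. The results of [10] give (H1), and also
$$\tau^3(x,y)\le1_{\{x=y\}}+C/k+C\chi^3/n\qquad(\mathsf p\le\mathsf p_c).$$
By [14], $\mathsf p_c=(k-1)^{-1}+O(k^{-3})$. Let $P_j$ be the $j$-step kernel of the non-backtracking walk. By [13, Lemma 7.1], there is $j_0=O(k\log k)$ with $(P_{j_0}+P_{j_0+1})/2\le(1+o(1))/n$.

Split each longer open path after $j_0$ or $j_0+1$ steps, apply BK, and average the two bounds. This gives
$$\tau\le g+(1+o(1))\chi/n,\qquad g=2\sum_{j\le j_0}P_j .$$

For $2i\le j\le j_0$ we have $\max P_j\le k^Ca^{2i}(0,0)\le C_ik^{C-i}$. Also $\|P_j(x,\cdot)\|_{4/3}\le(\max P_j)^{1/4}$. Taking $i$ large but fixed gives (H2) with $p=4/3$.

When $\epsilon=\Lambda n^{-1/3}$, the kernel $(\tau-g)_+$ has row sums $(1-o(1))\chi$ and entries at most $(1+o(1))\chi/n$. This gives (H3). Finally, Lemma 19 applies, and (7.3) gives $\ell=1$. This proves (b).

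### 8.3 Dense graphs

Let $a$ be $J$ divided by its top eigenvalue, which is of order $n$. Here constants may depend on the bounds in (c).

We first claim that $\sum_{j\le j_0}a^j\ge c/n$ entrywise, for some bounded $j_0$. Fix $x$. By the cut condition, $a(x,\cdot)\ge c/n$ on a set $S$ of size at least $cn$. While $|V\setminus S|\ge\eta n$, the cut condition provides at least $c_\eta n$ new vertices $y$ with $a(y,S)\ge c_\eta$, and we add these to $S$. After boundedly many rounds, $|V\setminus S|<\eta n$. If $\eta$ is small, every vertex then has $a(y,S)\ge c$. This proves the claim.

Normalise $\sum\psi^2=n$. From $\psi=a\psi$ we get $\psi\le C$, and the claim gives $\psi\ge c$. Apply the Perron–Frobenius theorem to the nonnegative matrix $\sum_{j\le j_0}a^j-c\psi\psi^\top/n$. It shows that the second eigenvalue of $a$ is at most $1-c$.

Thus, for $t=1-\epsilon$, the identity $G=I+ta+t^2aGa$ gives, entrywise,
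$$G:=(I-ta)^{-1}=I+\frac{\psi\psi^\top}{\epsilon n}+O(1/n).$$
Path counting gives $\tau\le G$.

For a lower bound when $x\ne y$, apply Bonferroni's inequality to the events "$xz$ is open and $z$ is joined to $y$ off $x$". By BK, $\tau^{\{x\}}(z,y)\ge\tau(z,y)-\tau(z,x)\tau(x,y)$. The pairwise intersections contribute at most
$$\sum_u(a\tau)(x,u)^2\tau(u,y)\le C\epsilon^{-3}n^{-2}.$$
Including the diagonal, we obtain, entrywise,
$$(I-ta)\tau\ge\Big(1-\frac C{\epsilon n}\Big)I-\frac C{\epsilon^3n^2}.$$
Multiply by $G\ge0$. For small $\epsilon$ this gives
$$\Big(1-\frac C{\epsilon^3n}\Big)G\le\tau\le G.\tag{8.1}$$

For the cluster tail, mark each vertex with probability $1-e^{-1/s}$. Let $u(x)$ be the probability that $x$ is joined to a mark at time $1$. Harris's inequality gives $1-u\ge\exp(-1/s-au)$, and hence
$$u+u^2/2\le1/s+au.$$
Pairing with $\psi$ gives $\sum u^2\le Cn/s$. Therefore $u\le1/s+au\le Cs^{-1/2}$, which is the required tail bound.

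So (H0)–(H3) hold with $t_c=1-Kn^{-1/3}$, for a large constant $K$. At level $-\Lambda$, (8.1) gives $(a\tau^3)(z,z)\le C\Lambda^{-3}$ and shows that $\chi$ is asymptotically proportional to $\psi$. Lemma 19 and (7.3) therefore give $L_n\sim(\|\psi\|_2/\|\psi\|_3)^2$.

Finally, for bounded kernels, convergence in cut norm implies convergence in operator norm. The uniform spectral gap then gives convergence of the Perron eigenfunctions in $L^2$, and hence in $L^3$ because they are uniformly bounded. This proves (c). ∎
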